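\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\BZ{\mathbb{Z}}
\def\BN{\mathbb{N}}
\def\BQ{\mathbb{Q}}
\def\BF{\mathbb{F}}
\def\CA{\mathcal{A}}
\def\CB{\mathcal{B}}
\def\CE{\mathcal{E}}
\def\CO{\mathcal{O}}
\def\CT{\mathcal{T}}
\def\DD{\mathcal{D}}
\def\bd{\mathbf{d}}
\def\bdelta{\boldsymbol{\delta}}
\def\sG{\mathsf{G}}
\def\sK{\mathsf{K}}
\def\sa{\mathsf{a}}
\def\one{\mathbf{1}}
\def\tor{\mathrm{tor}}
\def\hor{\iota_{\mathrm{hor}}}
\def\ver{\iota_{\mathrm{ver}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Div}{div}

\begin{document}

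\title[S-duality for $K$-theoretic Coulomb branches]{S-duality for $K$-theoretic Coulomb branches of affine quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantized $K$-theoretic Coulomb branches of superconformal affine ADE quiver gauge theories have the modular symmetry predicted by S-duality. The proof rests on an intrinsic description of Coulomb branches among the quotients of the double $K$-theoretic Hall algebra.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dualities of quiver gauge theories}

A quiver $Q$ and a dimension vector $\bd$ define a gauge theory in four dimensions. Its line operators form the $K$-theoretic Coulomb branch algebra $\CA_\bd$ of \cite{BFN,BFNQuiver}. They come in two basic kinds:

\begin{itemize}[leftmargin=*]
\item \emph{Wilson lines} are representations of the gauge group. They span a commutative subalgebra $\Gamma\subset \CA_\bd$.
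\item \emph{'t Hooft lines} are sheaves over the non-trivial orbits in the affine Grassmannian. The connected component on which such a sheaf lives is its magnetic charge.
\end{itemize}

\noindent Jindal and Negu\c{t} \cite{JN} realized $\CA_\bd$ as a quotient of the double of a $K$-theoretic Hall algebra. The prototype is the Jordan quiver, where the elliptic Hall algebra surjects onto the spherical double affine Hecke algebra \cite{SV}. Much of the power of this example comes from a modular symmetry of both algebras, which turns Wilson lines into 't Hooft lines \cite{Cherednik}.

\medskip

\noindent Physics predicts such a symmetry, called S-duality, whenever $Q$ is an affine Dynkin quiver and $\bd=n\bdelta$ is a multiple of the minimal imaginary root \cite{KMV,NP}. The expected duality group is the fundamental group of the moduli space of flat bundles on a varying elliptic curve, so it combines $SL_2(\BZ)$ with a double affine braid group. The definition of $\CA_\bd$ gives no hint of this, since the symmetry has to exchange equivariant parameters with connected components. Our main result constructs it.

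\begin{theorem}
\label{thm:main}
Let $Q$ be of type $\widehat A_r$ with $r\geq 2$, $\widehat D_r$, $\widehat E_6$, $\widehat E_7$ or $\widehat E_8$. For $n\geq 1$, let $\CB_n$ be the Coulomb branch algebra of dimension vector $n\bdelta$, in the symmetric form of Definition \ref{def:symmetric}. Then the automorphisms
$$
S,\qquad T_i,\qquad X_i\qquad (i\in I)
$$
of the quantum toroidal algebra (Subsection \ref{sub:dualities}), each composed with a suitable sign automorphism, descend to automorphisms of $\CB_n$. These act on the lattice $\BZ\bdelta\oplus\BZ\bdelta'$ of magnetic and electric charges through the whole of $SL_2(\BZ)$. In particular, $S$ takes Wilson lines of degree $k$ to operators of magnetic charge $k\bdelta$.
\end{theorem}

\noindent The theorem holds over the ring $R=\BZ[v^{\pm1},(1+v)^{-1}]$, where $q=v^2$ is the loop rotation parameter. In type $\widehat A$ one also adjoins an invertible mass $t$. Thus $q$ may be specialized to any non-zero complex number, including $1$ and all roots of unity. The algebra $\CB_n$ differs from $\CA_{n\bdelta}$ by the usual square roots of determinants, and the two become equal once these square roots are adjoined.

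\subsection{Coulomb branches among the quotients of the double}

The automorphisms in Theorem \ref{thm:main} are due to Miki \cite{Miki} and Laurie \cite{Laurie}. The difficulty is to show that they descend. The map to the Coulomb branch is built from Wilson lines, and we have no usable formula for the effect of $S$ on its kernel. We therefore describe these kernels in terms that every automorphism respects. The result is a converse to the theorem of \cite{JN}, over the field of fractions $\BF$ of $R$.

\begin{theorem}
\label{thm:rigid}
Let $Q$ be a connected simply-laced quiver with at least two vertices, and let $U$ be any of its shifted doubles (Subsection \ref{sub:double}). Suppose that $J\subset U$ is an ideal such that $U/J$ is a domain of finite Gelfand--Kirillov dimension. Then $J$ is the kernel of the homomorphism $\Phi_{\bd,P}$ of Subsection \ref{sub:fft}, for some dimension vector $\bd$ and some framing polynomials $P$ over a field extension of $\BF$.
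\end{theorem}

\subsection{Integral forms}

Theorem \ref{thm:rigid} produces the dualities over $\BF$. The algebra $\CB_n$ is cut out of $\CB_n\otimes\BF$ by one valuation for each prime of $R$, so it remains to control these valuations. We show that any automorphism turns each of them into a monomial valuation on a quantum torus. After that, integrality can be tested on the simplest monopole operators alone.

\subsection{Relation to previous work}

Cautis and Williams conjectured a categorical S-duality for theories with adjoint matter \cite[Conjecture 1.6]{CW2}. Schrader and Shapiro \cite{SS} identified the Coulomb branch algebras of quivers without loops with cluster algebras, so cluster modular groups act on them. For cyclic quivers one expects the mapping class group of a punctured torus to arise in this way. We know of no earlier construction of the modular symmetry for general $n$ in types $\widehat D$ and $\widehat E$. We use the following results and ideas:

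\begin{itemize}[leftmargin=*]
\item the difference operators of \cite{FT,Tsymbaliuk}, and the generators of the Coulomb branch provided by \cite{JN} together with \cite{Wheel};
\item the cluster structure of the pure $GL_d$ theory \cite{CW1};
\item generic Gelfand--Tsetlin modules, as in the theory of Galois orders \cite{FO}, and the standard argument for the rationality of $\ell$-weights, see \cite{Hernandez};
\item the control of automorphisms by valuations, an idea also developed for Poisson fields in \cite{HTWZ}.
\end{itemize}

\noindent Our results concern algebras. We do not prove that the dualities lift to the categories of \cite{CW2} or preserve their canonical bases. We also do not determine which of them extend so as to preserve $\CA_{n\bdelta}$ rather than its symmetric form.

\section{Doubles}

\subsection{Quivers}

Let $Q$ be a connected quiver with vertex set $I$, where $|I|\geq2$. We assume that it has no loops and at most one arrow between any two vertices. We write $i\sim j$ for adjacent vertices, $C$ for the Cartan matrix, and $\alpha_i$ for the standard basis of $\BZ^I$.

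Let $\sG$ be a finitely generated free abelian group with a basis containing $v$, and put
$$
q=v^2,\qquad R=\BZ[\sG][(1+v)^{-1}],\qquad \BF=\Frac R .
$$
For $i\sim j$, fix a monomial $t_{ij}=t_{ji}^{-1}$ in the basis elements other than $v$. For all other pairs put $t_{ij}=1$. In the notation of \cite{JN}, an arrow $i\to j$ has parameter $vt_{ij}$.

The \emph{affine case} refers to the quivers of Theorem \ref{thm:main}. In types $\widehat D$ and $\widehat E$ we take $\sG=v^\BZ$. In type $\widehat A$ we orient $Q$ cyclically, take $\sG=v^\BZ t^\BZ$, and put $t_{ij}=t$ for every arrow $i\to j$. We write $\bdelta=(m_i)_{i\in I}$ and fix a vertex $0$ with $m_0=1$.

\subsection{The shifted double}
\label{sub:double}

We work with the localized double in Drinfeld's normalization. Put
$$
g_{ij}(u)=\frac{v^{C_{ij}}t_{ij}u-1}{t_{ij}u-v^{C_{ij}}}
$$
and fix integers $a_i,b_i$. The $\BF$-algebra $U$ is generated by the coefficients of
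$$
e_i(z)=\sum_{k\in\BZ}e_{i,k}z^{-k},\qquad f_i(z)=\sum_{k\in\BZ}f_{i,k}z^{-k},
$$
$$
\psi_i^+(z)=z^{a_i}\big(K_i^++O(z^{-1})\big),\qquad \psi_i^-(z)=z^{b_i}\big(K_i^-+O(z)\big)
$$
and the inverses of the $K_i^\pm$. The coefficients of the $\psi$'s commute, and we impose
\begin{gather}
\psi_j^\pm(z)e_i(x)=g_{ji}(z/x)e_i(x)\psi_j^\pm(z),\qquad \psi_j^\pm(z)f_i(x)=g_{ji}(z/x)^{-1}f_i(x)\psi_j^\pm(z), \label{eqn:psi}\\
e_i(z)e_j(x)=g_{ij}(z/x)e_j(x)e_i(z),\qquad f_i(z)f_j(x)=g_{ij}(z/x)^{-1}f_j(x)f_i(z), \label{eqn:ee}\\
[e_i(z),f_j(x)]=\delta_{ij}(v-v^{-1})\,\delta(z/x)\big(\psi_i^+(z)-\psi_i^-(z)\big), \label{eqn:ef}
\end{gather}
together with the usual Serre relations. Denominators are cleared in \eqref{eqn:ee}. Our $e_{i,k}$ and $f_{i,k}$ are $v-v^{-1}$ times the customary generators.

For $k\neq0$, the matrix $\big((v^{kC_{ji}}-v^{-kC_{ji}})t_{ji}^{-k}\big)_{j,i}$ is invertible, as one sees from the extreme powers of $v$. Taking logarithms in \eqref{eqn:psi} thus gives elements $p_{i,k}$ such that
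\begin{equation}
\label{eqn:p}
[p_{j,k},e_{i,l}]=\delta_{ij}e_{i,k+l},\qquad [p_{j,k},f_{i,l}]=-\delta_{ij}f_{i,k+l}.
\end{equation}
Together with the $K_i^\pm$ and their inverses, they generate the same algebra as the coefficients of the $\psi$'s and those inverses. We call it the Cartan subalgebra.

\subsection{Dualities of the double}
\label{sub:dualities}

In the affine case, take $a_i=b_i=0$, write $K_i=K_i^+$, and let
$$
U^\tor=U\Big/\Big(K_i^+K_i^-=1,\ \prod_{i\in I}K_i^{m_i}=1\Big).
$$
This is the quantum toroidal algebra with both central charges equal to $1$. It is graded by $\BZ^I\oplus\BZ\bdelta'$, with $\deg e_{i,k}=\alpha_i+k\bdelta'$ and $\deg f_{i,k}=-\alpha_i+k\bdelta'$. There are two evident families of automorphisms.

\begin{itemize}[leftmargin=*]
\item The \emph{sign automorphism} attached to $\epsilon\in\{\pm1\}^I$ with $\prod_i\epsilon_i^{m_i}=1$ multiplies $f_i(z)$ and $\psi_i^\pm(z)$ by $\epsilon_i$.
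\item The automorphism $X_i$ sends $e_{i,k}\mapsto e_{i,k+1}$ and $f_{i,k}\mapsto f_{i,k-1}$, and fixes the other generators.
\end{itemize}

\noindent Let $U'$ be the quantum loop algebra with affine Dynkin diagram $Q$. It has Chevalley generators $E_i,F_i,K_i^{\pm1}$ for $i\in I$, and Drinfeld generators $x^\pm_{i,k}$ for $i\neq0$. It has two anti-involutions, both inverting the $K_i$: one, $\sigma$, fixes all $E_i$ and $F_i$, and the other, $\eta$, sends $x_{i,k}^\pm\mapsto x^\pm_{i,-k}$. There are homomorphisms
$$
\hor,\ver:U'\longrightarrow U^\tor .
$$
The first sends $(v-v^{-1})E_i$ and $(v-v^{-1})F_i$ to $e_{i,0}$ and $f_{i,0}$. The second sends $(v-v^{-1})x^\pm_{i,k}$ to $e_{i,k}$ and $f_{i,k}$, up to powers of $t$.

\begin{theorem}[\cite{Miki} in type $\widehat A$, \cite{Laurie} in general]
\label{thm:miki}
There is an automorphism $S$ of $U^\tor$ such that
$$
S\circ\ver=\hor,\qquad S\circ\hor=\ver\circ\eta\circ\sigma .
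$$
For each $i\in I$ there is an automorphism $T_i$ of $U^\tor$ with the following properties. It fixes the currents at the vertices $j\neq i$ not adjacent to $i$. For $j\sim i$, it acts by Lusztig's braid operator on the image of the quantum loop algebra of $\mathfrak{sl}_3$ attached to $\{i,j\}$.
\end{theorem}

\noindent In these references $S$ exchanges the two central charges up to inversion, so it passes to our quotient. Comparing the degrees of the Chevalley generators gives
\begin{equation}
\label{eqn:lattice}
S:\ \bdelta'\mapsto\bdelta,\quad \bdelta\mapsto-\bdelta',\qquad\qquad X_i:\ \bdelta'\mapsto\bdelta',\quad \bdelta\mapsto\bdelta+m_i\bdelta',
\end{equation}
while $T_i$ fixes $\bdelta$ and $\bdelta'$.

\subsection{An integral form}

For a subset $\Sigma$ of an $\BF$-algebra, let $\langle\Sigma\rangle$ be the smallest $R$-subalgebra that contains $\Sigma$ and is closed under $(a,b)\mapsto [a,b]/(v-1)$. Since $1+v$ is a unit of $R$, it is also closed under all the brackets
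\begin{equation}
\label{eqn:bracket}
(a,b)\mapsto\frac{ab-v^kba}{v-v^{-1}},\qquad k\in\BZ .
\end{equation}
Put $U^\flat=\langle e_{i,k},f_{i,k},K_i^{\pm1}\rangle\subset U^\tor$.

\begin{proposition}
\label{prop:flat}
The automorphisms $S$, $T_i$, $X_i$ and the sign automorphisms map $U^\flat$ onto itself.
\end{proposition}

\begin{proof}
This is clear for $X_i$ and for signs. Let
$$
U'^\flat=\big\langle (v-v^{-1})E_i,\ (v-v^{-1})F_i,\ K_i^{\pm1}\big\rangle\subset U' .
$$
The diagram is simply-laced. So a braid operator or its inverse sends each of these generators either to a bracket \eqref{eqn:bracket} of two generators or to a product of generators, up to a unit. Hence the extended affine braid group preserves $U'^\flat$.

By \cite{Beck}, the $x_{i,k}^\pm$ are, up to sign, images of $E_i$ and $F_i$ under this group. So $U'^\flat$ contains all $(v-v^{-1})x^\pm_{i,k}$. Conversely, $(v-v^{-1})E_0$ and $(v-v^{-1})F_0$ are iterated brackets \eqref{eqn:bracket} of these elements, up to units of $R$ and monomials in the $K_i$ \cite{Jing}. Therefore
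$$
U'^\flat=\big\langle (v-v^{-1})x^\pm_{i,k},\ K_i^{\pm1}\big\rangle .
$$
The first description shows that $\sigma$ preserves $U'^\flat$, and the second shows that $\eta$ does. The same discussion for the quantum loop algebra of $\mathfrak{sl}_3$ proves the claim about $T_i$.

It remains to check that $U^\flat=\langle\hor(U'^\flat)\cup\ver(U'^\flat)\rangle$, since $S$ exchanges these two sets. The right-hand side lies in $U^\flat$. It contains $e_{0,0}$, $f_{0,0}$, and all $e_{i,k}$, $f_{i,k}$ with $i\neq0$. Choose $j\sim0$. The right-hand side then contains
$$
H_\pm=K_j^{\mp1}\,\frac{[e_{j,\pm1},f_{j,0}]}{v-v^{-1}} .
$$
By \eqref{eqn:psi} and \eqref{eqn:ef}, the element $[H_\pm,e_{0,k}]/(v-v^{-1})$ is a unit of $R$ times $e_{0,k\pm1}$, and likewise for $f$. This gives the remaining generators.
\end{proof}

\section{The Coulomb branch}

\subsection{The BFN algebra}
\label{sub:bfn}

Fix $\bd\in\BN^I$ and put $|\bd|=\sum_id_i$. Consider the ring of difference operators
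$$
\DD=\BF(w_{ia})[D_{ia}^{\pm1}]_{i\in I,\,1\leq a\leq d_i},\qquad D_{ia}w_{jb}=q^{\delta_{ij}\delta_{ab}}w_{jb}D_{ia},
$$
with its action of $W=\prod_iS_{d_i}$. We give $D_{ia}^{-1}$ the magnetic charge $\alpha_i$. The \emph{leading term} of an operator is its term $c(w)D^\lambda$ with lexicographically largest $\lambda$.

Localization embeds the unframed Coulomb branch algebra $\CA_\bd$, taken over $R$, into $\DD^W$. We use the following standard facts, see \cite[Sections 5 and 6]{BFN}, and \cite{DK,SS} for $K$-theory.

\begin{enumerate}[leftmargin=*,label=(\alph*)]
\item The algebra $\CA_\bd$ is generated by $\Gamma=R[w_{ia}^{\pm1}]^W$ and the dressed minuscule monopole operators. It is contained in the Coulomb branch algebra of the quiver with the same vertices and no arrows.
\item It has an $R$-basis with leading terms $\rho_\lambda\,m\,D^\lambda$. Here $\lambda$ runs over the dominant coweights, and $m$ runs over the orbit sums of monomials in $w$ under the stabilizer of $\lambda$. The function $\rho_\lambda$ is a product of factors $(1-\gamma w_{ia}/w_{jb})^{\pm1}$ with $\gamma\in\sG$ and $(i,a)\neq(j,b)$, and $\rho_0=1$.
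\end{enumerate}

\subsection{The homomorphism to difference operators}
\label{sub:fft}

Adjoin to $\DD$ the square roots
$$
\Delta_i=(w_{i1}\cdots w_{id_i})^{1/2},\qquad D_{ia}\Delta_j=v^{\delta_{ij}}\Delta_jD_{ia},
$$
with $\Delta_i=1$ if $d_i=0$. Put
$$
\kappa_i=\Delta_i\prod_{j\to i}\Delta_j^{-1},\qquad \sK_i=\prod_{j\in I}\Delta_j^{C_{ij}},\qquad
\Psi_i(z)=\sK_i\,\frac{\prod_{j\sim i}\prod_b\big(1-\frac{t_{ji}w_{jb}}{z}\big)}{\prod_a\big(1-\frac{w_{ia}}{vz}\big)\big(1-\frac{vw_{ia}}{z}\big)} .
$$
Let $P_i(z)$ be Laurent polynomials over a field extension of $\BF$, such that $P_i\Psi_i$ has the orders at $\infty$ and $0$ prescribed by $a_i$ and $b_i$. Send $\psi_i^\pm(z)$ to the expansions of $P_i(z)\Psi_i(z)$, and
\begin{align}
e_{i,k}&\mapsto\kappa_i\sum_{a}\Big(\frac{w_{ia}}{v}\Big)^k\,\frac{\prod_{j\to i}\prod_b\big(1-\frac{vt_{ji}w_{jb}}{w_{ia}}\big)}{\prod_{b\neq a}\big(1-\frac{w_{ib}}{w_{ia}}\big)}\,D_{ia}^{-1},\label{eqn:e}\\
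f_{i,k}&\mapsto-\sK_i\kappa_i^{-1}\sum_{a}(vw_{ia})^kP_i(vw_{ia})\,\frac{\prod_{i\to j}\prod_b\big(1-\frac{t_{ji}w_{jb}}{vw_{ia}}\big)}{\prod_{b\neq a}\big(1-\frac{w_{ib}}{w_{ia}}\big)}\,D_{ia}.\label{eqn:f}
\end{align}
This defines a homomorphism $\Phi_{\bd,P}$ on $U$, by \cite{FT,Tsymbaliuk}. Each defining relation involves at most two vertices, so only the case of rank two is needed. The roots of $P_i$ are the masses of the framing at $i$.

\subsection{The symmetric form}

From now until the end of this section we are in the affine case, with $\bd=n\bdelta$. Then $\Psi_i(\infty)=\sK_i$, $\Psi_i(0)=\sK_i^{-1}$ and $\prod_i\sK_i^{m_i}=1$. So $\Phi_{\bd,1}$ factors through a homomorphism $\Phi_n$ on $U^\tor$. It is graded if we put $\deg w_{ia}=\bdelta'$ and $\deg(\kappa_iD_{ia}^{-1})=\alpha_i$. For $\beta\in\BZ^I$ write $\kappa^\beta=\prod_i\kappa_i^{\beta_i}$.

\begin{definition}
\label{def:symmetric}
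The symmetric form $\CB_n\subset\DD[\Delta]$ is the span of the products $\kappa^\beta\sK a$, where $\sK$ is a Laurent monomial in the $\sK_i$ and $a\in\CA_{n\bdelta}$ has magnetic charge $\beta$.
\end{definition}

\noindent This is an $R$-algebra, and $\CB_n[\Delta]=\CA_{n\bdelta}[\Delta]$. In particular, the two classical Coulomb branches have a common finite \'etale cover.

Let $n\geq1$ and let $\pi$ be a prime element of $R$. The $\pi$-adic valuation extends to the Gauss valuation on $\BF(w,\Delta)$. Let $\val_\pi$ of an operator be the minimum of the valuations of its coefficients. This is a valuation on $\DD[\Delta]$, because difference operators over the residue field form a domain. By fact (b), $\CB_n$ has an $R$-basis whose leading terms remain independent modulo every $\pi$. Therefore
\begin{equation}
\label{eqn:saturated}
\CB_n=\big\{b\in\CB_n\otimes\BF\ \big|\ \val_\pi(b)\geq0\text{ for all }\pi\big\}.
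\end{equation}

\begin{proposition}
\label{prop:onto}
We have $\Phi_n(U^\tor)=\CB_n\otimes\BF$ and $\Phi_n(U^\flat)\subset\CB_n$.
\end{proposition}

\begin{proof}
Up to the factors $\kappa_i$ and $\sK_i$, invertible Wilson lines and a shift of $k$, the operators \eqref{eqn:e} and \eqref{eqn:f} are the dressed monopole operators of charge $\pm\alpha_i$. So they lie in $\CB_n$. Difference operators commute modulo $v-1$, so \eqref{eqn:saturated} shows that $\CB_n$ is closed under $[a,b]/(v-1)$. This proves the second claim and one inclusion in the first.

The image of $\Phi_n$ contains the $\sK_i^{\pm1}$. It contains $\Gamma$, because $\Phi_n(p_{i,k})$ is a non-zero multiple of $\sum_aw_{ia}^k$. By \cite[Proposition 4.3]{JN}, the minuscule monopole operators are images of explicit shuffle elements, up to dressing by $\Gamma$. Over $\BF$ these shuffle elements are polynomials in those of degree $\pm\alpha_i$, by the main theorem of \cite{Wheel} (see \cite[Theorem 2.4]{JN}). That theorem applies because $q$ is not a root of unity and every arrow of the doubled quiver has a parameter of degree one in $v$. Fact (a) now gives the other inclusion.
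\end{proof}

\noindent The next statement is proved in Appendix B.

\begin{proposition}
\label{prop:integral}
The algebra $\CB_n\otimes\BF$ is a domain of Gelfand--Kirillov dimension $2|\bd|$. If an $\BF$-algebra automorphism $\theta$ of it sends all $\Phi_n(e_{i,k})$ and $\Phi_n(f_{i,k})$ into $\CB_n$, then $\theta(\CB_n)\subset\CB_n$.
\end{proposition}

\subsection{S-duality}

We first specialize Theorem \ref{thm:rigid}, which is proved in Appendix A.

\begin{proposition}
\label{prop:toroidal}
Every ideal of $U^\tor$ whose quotient is a domain of finite Gelfand--Kirillov dimension has the form $\epsilon(\Ker\Phi_n)$, for some $n\geq0$ and some sign automorphism $\epsilon$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:rigid}, the ideal comes from some $\Phi_{\bd,P}$. The function $P_i\Psi_i$ is regular and non-zero at $0$ and $\infty$. So $P_i$ is a polynomial in $z^{-1}$ of degree $(C\bd)_i$, and hence $C\bd\geq0$. Since $\bdelta\cdot C\bd=0$, we get $C\bd=0$. Thus $\bd=n\bdelta$ and each $P_i$ is a constant. The two relations defining $U^\tor$ give $P_i^2=1$ and $\prod_iP_i^{m_i}=1$.
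\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\theta$ be any automorphism of $U^\tor$ that maps $U^\flat$ onto itself, and let $J=\Ker\Phi_n$. By Proposition \ref{prop:onto}, we have $U^\tor/\theta(J)\cong\CB_n\otimes\BF$. Propositions \ref{prop:integral} and \ref{prop:toroidal} give $\theta(J)=\epsilon(\Ker\Phi_{n'})$ for some $n'$ and $\epsilon$. Comparing Gelfand--Kirillov dimensions gives $n'=n$. Hence $\epsilon\theta$ preserves $J$ and induces an automorphism of $\CB_n\otimes\BF$.

This automorphism and its inverse send every $\Phi_n(e_{i,k})$ and $\Phi_n(f_{i,k})$ into $\Phi_n(U^\flat)\subset\CB_n$. By Proposition \ref{prop:integral}, it restricts to an automorphism of $\CB_n$. Proposition \ref{prop:flat} allows us to take $\theta=S$, $T_i$ or $X_i$. Signs do not affect degrees, so the statements about charges follow from \eqref{eqn:lattice} and $m_0=1$.
\end{proof}

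\noindent For the Jordan quiver, the modular symmetry turns Wilson lines into the Macdonald operators. Here is the counterpart for our quivers.

\begin{corollary}
Let $H_{i,r}\in\CB_n$ be the image under $S$ of the $r$-th elementary symmetric function of $w_{i1},\dots,w_{id_i}$. The $H_{i,r}$ are $|\bd|$ algebraically independent commuting $q$-difference operators in $|\bd|$ variables, and $H_{i,r}$ has magnetic charge $r\bdelta$. Moreover, $H_{0,n}$ is an invertible Wilson line in $\Gamma[\Delta]$ times the 't Hooft line $\prod_{i,a}D_{ia}^{-1}$.

At $v=1$, the dualities become Poisson automorphisms of the Coulomb branch, and the $H_{i,r}$ form a second completely integrable system on it.
\end{corollary}

\begin{proof}
Only the formula for $H_{0,n}$ needs an argument. This operator is invertible, so it has a single term. It is $W$-invariant of charge $n\bdelta$, so its shift is $\prod_{i,a}D_{ia}^{-1}$. This shift is a unit of $\CA_{n\bdelta}$. By fact (b), the coefficient is therefore a unit of $\Gamma[\Delta]$.
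\end{proof}

\section{Appendix A: quotients of the double}

\subsection{The generic module}

We prove Theorem \ref{thm:rigid}. Let $B=U/J$, and let $\Lambda\subset B$ be the image of the Cartan subalgebra. It is a commutative domain of finite transcendence degree over $\BF$. Let $\Bbbk$ be an algebraic closure of $\Frac\Lambda$, and consider the $U$-module
$$
V=B\otimes_\Lambda\Bbbk,\qquad \one=1\otimes1 .
$$
Since $B$ is a domain and $\Bbbk$ is flat over $\Lambda$, the annihilator of $V$ is $J$, and every non-zero element of $\Lambda$ acts injectively on $V$.

A \emph{weight} is a homomorphism $\chi:\Lambda\to\Bbbk$ whose generalized eigenspace $V_\chi$ is non-zero. By the previous sentence, \emph{every weight is injective}. For $i\in I$ and $x\in\Bbbk^*$, let $\chi g_{i,x}^{\pm1}$ be the character of the Cartan subalgebra obtained by multiplying $\chi(\psi_j^+(z))$ and $\chi(\psi_j^-(z))$ by $g_{ji}(z/x)^{\pm1}$, for all $j$. We say that a weight $\chi$ has a \emph{move of color $i$ at $x$} if one of the two characters $\chi g_{i,x}^{\pm1}$ is a weight.

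\begin{lemma}
\label{lem:recurrence}
For every $i$ there are $c_0,\dots,c_d\in\Lambda$ with $c_0c_d\neq0$ such that $\sum_le_{i,k+l}c_l=0$ in $B$ for all $k\in\BZ$. The same holds for $f$.
\end{lemma}

\begin{proof}
By \eqref{eqn:p}, it suffices to find one non-trivial relation. If there is none, identify $\sum_ke_{i,k}\Lambda$ with $\Lambda[z^{\pm1}]$ by $e_{i,k}c\mapsto z^kc$. Left multiplication by $\Lambda$ then defines a homomorphism
$$
\Lambda\to\Lambda[z^{\pm1}],\qquad p_{j,k}\mapsto p_{j,k}+\delta_{ij}z^k,\qquad K_j^\pm\mapsto v^{\pm C_{ij}}K_j^\pm .
$$
Iterating $N$ times gives a homomorphism $\Lambda\to\Bbbk[z_1^{\pm1},\dots,z_N^{\pm1}]$. The $\Bbbk$-algebra generated by its image contains all the power sums of $z_1,\dots,z_N$. So $\Lambda$ has transcendence degree at least $N$ for every $N$, a contrad. The proof for $f$ is the same.
\end{proof}

\noindent Let $Y\subset V_\chi$ be a finite-dimensional $\Lambda$-stable subspace. The elements $c_0$ and $c_d$ are invertible on $Y$. So the maps $e_{i,k}c|_Y$, with $k\in\BZ$ and $c\in\Lambda$, span a finite-dimensional space. Decompose it into generalized eigenspaces of the operator $[p_{i,1},\cdot\,]$, which raises $k$ by one. By \eqref{eqn:psi} and \eqref{eqn:p}, we obtain finite sums
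\begin{equation}
\label{eqn:components}
e_{i,k}|_Y=\sum_xe^x_{i,k},\qquad f_{i,k}|_Y=\sum_xf^x_{i,k},
\end{equation}
where $e^x_{i,k}$ maps $Y$ to $V_{\chi g_{i,x}}$ and $f^x_{i,k}$ maps $Y$ to $V_{\chi g_{i,x}^{-1}}$. As a function of $k$, each summand is $x^k$ times a polynomial. Since $\one$ generates $V$, it follows that $V$ is the direct sum of the $V_\chi$.

\begin{lemma}
\label{lem:poles}
For a weight $\chi$, the series $\chi(\psi_i^\pm(z))$ are the expansions of one rational function $\psi_i^\chi(z)$. At each of its poles $x\in\Bbbk^*$, the weight $\chi$ has a move of color $i$.
\end{lemma}

\begin{proof}
Let $\psi_{i,k}$ be the coefficient of $z^{-k}$ in $(v-v^{-1})(\psi_i^+(z)-\psi_i^-(z))$. Projecting \eqref{eqn:ef} to $V_\chi$ gives
\begin{equation}
\label{eqn:diagonal}
\psi_{i,k+l}|_Y=\sum_x\big(e^x_{i,k}f^x_{i,l}-f^x_{i,l}e^x_{i,k}\big).
\end{equation}
Take $l=0$ and let $Y$ be spanned by an eigenvector. Then $\chi(\psi_{i,k})$ is a finite sum of terms $x^k\cdot(\text{polynomial in }k)$, and $x$ can only occur if $\chi$ has a move of color $i$ at $x$. This is equivalent to the lemma.
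\end{proof}

\subsection{Divisors}

Let $\Div\chi\in\BZ[\Bbbk^*]^I$ be the divisor of $(\psi_j^\chi)_{j\in I}$ on $\Bbbk^*$. The group $\BZ[\Bbbk^*]^I$ is a module over $\BZ[\sG]$, and we write $[x]$ for the element of a group ring attached to $x$. For $w\in\Bbbk^*$, let $\sa_i(w)$ be the divisor contributed to $(\Psi_j)_{j\in I}$ by one variable of color $i$ and value $w$. Its components are
$$
-[vw]-[w/v]\ \text{ at }i,\qquad [t_{ij}w]\ \text{ at }j\sim i,\qquad 0\ \text{ elsewhere}.
$$
For fixed $w$, the $\sa_i(w)$ are linearly independent over $\BZ[\sG]$. The divisor of $(g_{ji}(z/x))_{j\in I}$ is $([v]-[v^{-1}])\,\sa_i(x)$. For a coset $c\in\Bbbk^*/\sG$, let $\Div_c\chi$ be the part of $\Div\chi$ supported on $c$.

\begin{lemma}
\label{lem:shape}
Suppose that $\chi$ has a move of color $i$ at a point of the coset $c$. Then $\Div_c\chi=\sa_i(w)$ for some $w\in c$. Moreover, the only weights obtained from $\chi$ by moves in $c$ are $\chi g_{i,vw}$ and $\chi g_{i,w/v}^{-1}$.
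\end{lemma}

\begin{proof}
Call the \emph{shape} of $\Div_c\chi$ its class in $\BZ[\sG]^I$ up to translation by $\sG$. Two weights $\chi$ and $\chi'$ are injective. So $\chi'\chi^{-1}$ extends to an $\BF$-isomorphism between the algebraic closures in $\Bbbk$ of the fraction fields of their images. This isomorphism takes $\Div\chi$ to $\Div\chi'$ and commutes with multiplication by $\sG$. Hence all weights have the same multiset of non-zero shapes.

Now let $\chi'=\chi g_{i,x}^{\pm1}$ with $x\in c$. The two divisors differ only on $c$, so $\Div_c\chi$ and $\Div_c\chi'$ have the same shape. Thus for some $\gamma\in\sG$ we have
\begin{equation}
\label{eqn:shape}
([\gamma]-1)\Div_c\chi=\pm([v]-[v^{-1}])\,\sa_i(x).
\end{equation}
Choose $j\sim i$. The $j$-th component of \eqref{eqn:shape} shows that $[\gamma]-1$ divides $[v^2]-1$. So $v^2$ is a power of $\gamma$, and $\gamma\in\{v^{\pm1},v^{\pm2}\}$. Dividing by $[\gamma]-1$, we find that for some $w\in c$
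$$
\Div_c\chi=\pm\sa_i(w)\qquad\text{or}\qquad \Div_c\chi=\pm\big(\sa_i(w)+\sa_i(vw)\big).
$$
By linear independence, all the moves of $\chi$ in $c$ have the same color $i$. If the sign above were negative, then $\psi_j^\chi$ would have a pole in $c$. Lemma \ref{lem:poles} would give a move of color $j$, so the sign is positive.

Suppose that $\Div_c\chi=\sa_i(w)+\sa_i(vw)$. Then \eqref{eqn:shape} forces $x=vw$ for the sign $+$ and $x=w$ for the sign $-$. But $\psi_i^\chi$ has four distinct poles in $c$, which contradicts Lemma \ref{lem:poles}. Hence $\Div_c\chi=\sa_i(w)$, and \eqref{eqn:shape} forces $x=vw$ for the sign $+$ and $x=w/v$ for the sign $-$.
\end{proof}

\noindent On a coset without moves, $\Div_c\chi$ is effective by Lemma \ref{lem:poles}. Apply this and Lemma \ref{lem:shape} to the weight $\chi_0$ of $\one$. We obtain a dimension vector $\bd$ and values $w_{ia}\in\Bbbk^*$ in pairwise distinct cosets. After choosing the square roots $\Delta_i$, we also obtain $P_i\in\Bbbk[z^{\pm1}]$ with no roots in these cosets, such that
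$$
\psi_i^{\chi_0}(z)=P_i(z)\Psi_i(z).
$$
A move replaces one $w_{ia}$ by $q^{\pm1}w_{ia}$, and $\Delta_i$ by $v^{\pm1}\Delta_i$. Every weight is reached from $\chi_0$ by moves, so it is given by the same formula with shifted values $q^{\lambda_{ia}}w_{ia}$.

\subsection{Identification of the module}

Let $\chi$ be any weight, and let $w_{ia}$ now denote its own values. By Lemma \ref{lem:shape}, the only summands in \eqref{eqn:components} are
$$
e_{ia,k}=e_{i,k}^{vw_{ia}},\qquad f_{ia,k}=f_{i,k}^{w_{ia}/v}.
$$

\begin{lemma}
\label{lem:semisimple}
The operators $e_{ia,0}$ and $f_{ia,0}$ are injective on each $V_\chi$. If $y\in V_\chi$ is an eigenvector for $\Lambda$, then
$$
e_{ia,k}y=(vw_{ia})^ke_{ia,0}y,\qquad f_{ia,k}y=(w_{ia}/v)^kf_{ia,0}y .
$$
Moreover, $f_{ia,0}e_{ia,0}$ and $e_{ia,0}f_{ia,0}$ act on $y$ by non-zero scalars that depend only on $\chi$.
\end{lemma}

\begin{proof}
In \eqref{eqn:diagonal}, the part with exponential $x=vw_{ia}$ is $-f_{ia,l}e_{ia,k}$, and the part with exponential $x=w_{ia}/v$ is $e_{ia,k}f_{ia,l}$. The left-hand side takes values in the image of $\Lambda\otimes\Bbbk$ in $\mathrm{End}(Y)$, which is a local algebra. Both points are simple poles of $\psi_i^\chi$. So modulo the maximal ideal, each of the two parts is $x^{k+l}$ times a non-zero constant determined by the residue of $\psi_i^\chi$ at $x$.

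Taking $k=l=0$, we see that $f_{ia,0}e_{ia,0}$ and $e_{ia,0}f_{ia,0}$ are invertible on $Y$. This gives injectivity. For $Y=\Bbbk y$ the maximal ideal is zero, which gives the last claim. It also gives
$$
f_{ia,0}\big(e_{ia,k}y-(vw_{ia})^ke_{ia,0}y\big)=0,
$$
so the formula for $e$ follows from injectivity. The formula for $f$ is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Lemma \ref{lem:semisimple} and \eqref{eqn:p}, the operators $e_{ia,0}$ and $f_{ia,0}$ take eigenvectors to eigenvectors. Hence $\Lambda$ acts semisimply on $V$. Each $e_{ia,0}$ is invertible, and on every weight space $f_{ia,0}$ is a prescribed multiple of its inverse. For $(i,a)\neq(j,b)$, relation \eqref{eqn:ee} gives
$$
e_{ia,0}\,e_{jb,0}=g_{ij}(w_{ia}/w_{jb})\,e_{jb,0}\,e_{ia,0}\qquad\text{on }V_\chi .
$$
The scalar is finite and non-zero, because $w_{ia}$ and $w_{jb}$ lie in distinct cosets. So the ordered products $\prod e_{ia,0}^{\lambda_{ia}}\one$, for $\lambda\in\BZ^{|\bd|}$, form a basis of $V$. In this basis, the action of $U$ depends only on $\chi_0$.

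Let $V'$ have a basis indexed by the points of the orbit of $(w,\Delta)$ under the shifts, where $(w,\Delta)$ are the values attached to $\chi_0$. Functions act on $V'$ by evaluation, and $D_{ia}^{-1}$ passes from $w_{ia}$ to $qw_{ia}$. The coefficients in \eqref{eqn:e} and \eqref{eqn:f} are finite and non-zero on this orbit. So $\Phi_{\bd,P}$ makes $V'$ a $U$-module. The description in the previous paragraph applies to it with the same $\chi_0$, hence $V'\cong V$.

The orbit is Zariski dense in the torus with coordinates $w_{ia},\Delta_i$, because $v$ is not a root of unity. So the annihilator of $V'$ is $\Ker\Phi_{\bd,P}$, and this ideal equals $J$.
\end{proof}

\section{Appendix B: valuations}

\subsection{Generators at a prime}

We prove Proposition \ref{prop:integral}. Write $\CB=\CB_n$, and identify $e_{i,k}$ and $f_{i,k}$ with their images under $\Phi_n$. Let $\CE\subset\CB$ be the $R$-subalgebra generated by these and the $\sK_i^{\pm1}$. Fix a prime $\pi$ of $R$ and write $\val=\val_\pi$.

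\begin{lemma}
\label{lem:generators}
Let $b=\kappa^\beta\sK a$, where $\sK$ is a monomial in the $\sK_i$ and $a\in\DD^W$ has charge $\beta$ and $\val(a)\geq0$. Then $gb\in\Gamma\CE$ for some $g\in\Gamma$ with $\val(g)=0$.
\end{lemma}

\begin{proof}
Let $\CO\subset\BF(w)$ be the valuation ring. We claim that $\CO\CE$ contains $\kappa^\beta\sK D^\lambda$ for all $\sK$ and $\lambda$, where $\beta$ is the charge of $D^\lambda$. This is clear for $\lambda=0$. Suppose it holds for $\lambda$. By \eqref{eqn:e}, we have
$$
\kappa^\beta D^\lambda\, e_{i,k}=\sum_ax_a^k\,u_a\,\kappa^{\beta+\alpha_i}D^\lambda D_{ia}^{-1},\qquad x_a=q^{\lambda_{ia}}w_{ia}/v,
$$
where the $u_a$ are units of $\CO$ independent of $k$. The differences of the $x_a$ are also units. Inverting a Vandermonde matrix gives the claim for each $D^\lambda D_{ia}^{-1}$. Formula \eqref{eqn:f} does the same for $D^\lambda D_{ia}$, and the claim follows by induction.

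Thus $b=\sum_so_sy_s$ with $o_s\in\CO$ and $y_s\in\CE$. The group $W$ acts faithfully on the residue field of $\CO$, so there is $\tau\in\CO$ with $\mathrm{tr}_W(\tau)=1$. Since $b$ and the $y_s$ are $W$-invariant, we have $b=\sum_s\mathrm{tr}_W(\tau o_s)y_s$. Finally, $\CO^W$ is the localization of $\Gamma$ at $\pi$.
\end{proof}

\subsection{A quantum torus}

For $i\in I$, $1\leq r\leq d_i$ and $\ell\in\{0,1\}$, put
$$
Z_{i,r,\ell}=\sum_{|A|=r}\ \prod_{a\in A}w_{ia}^\ell\prod_{a\in A,\,b\notin A}\Big(1-\frac{w_{ib}}{w_{ia}}\Big)^{-1}\prod_{a\in A}D_{ia},
$$
where $A$ runs over subsets of $\{1,\dots,d_i\}$. By \cite[Theorem 1.3]{CW1}, for fixed $i$ these operators form, up to scalars, a quantum cluster of the Coulomb branch algebra of the pure $GL_{d_i}$ theory. So they $q$-commute. By fact (a) and the quantum Laurent phenomenon \cite{BZ}, every element of $\CA_\bd$ is a Laurent polynomial in them.

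The Laurent monomials in the $Z_{i,r,\ell}$ and $\Delta_i$ can be normalized as elements $X^{\lambda,\mu}$ of $\Frac\DD[\Delta]$ with leading terms $w^\mu\rho'_\lambda D^\lambda$. Here $\lambda\in\BZ^{|\bd|}$, the monomial $w^\mu$ is any Laurent monomial in $w$ and $\Delta$, and $\rho'_\lambda$ depends only on $\lambda$, with $\val(\rho'_\lambda)=0$ and $\rho_0'=1$.

Let $\CT$ be the $\BF$-algebra generated by the $\kappa_i^rZ_{i,r,\ell}$, the $\sK_i$, the $\Delta_i^2$ and their inverses. It has a basis $X^h$, where $h=(\lambda,\mu)$ runs over a lattice $M$ of rank $2|\bd|$. This lattice contains all $(0,\mu)$ with $\mu$ integral. We have
$$
X^hX^{h'}=v^{\{h,h'\}}X^{h'}X^h,\qquad \{(\lambda,\mu),(\lambda',\mu')\}=2(\lambda\cdot\mu'-\lambda'\cdot\mu),
$$
and this form is integral and non-degenerate. By construction and Lemma \ref{lem:generators},
\begin{equation}
\label{eqn:sandwich}
\CB\subset\CT\subset\Frac\CB .
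\end{equation}
Comparing leading terms gives two more properties.

\begin{itemize}[leftmargin=*]
\item We have $\val\big(\sum_hc_hX^h\big)=\min_h\val(c_h)$.
\item If $g=\sum_\mu c_\mu w^\mu\in\Gamma$, then the coefficient of $X^{0,\mu}$ in $g$ is $c_\mu$.
\end{itemize}

\noindent The first inclusion in \eqref{eqn:sandwich} shows that $\CB\otimes\BF$ is a domain of Gelfand--Kirillov dimension at most $2|\bd|$. Fix a total order on the group $M$. By the second inclusion, the largest exponents of the non-zero elements of $\CB$ generate $M$. Choose $2|\bd|$ elements whose largest exponents are linearly independent. Their ordered monomials are linearly independent, so the dimension is exactly $2|\bd|$.

\subsection{Rigidity of the valuations}

Let $\theta$ be an $\BF$-algebra automorphism of $\CB\otimes\BF$. It extends to $\Frac\CB=\Frac\CT$. Put $\val'=\val\circ\,\theta$, and let $\xi:M\to\BZ$ be the homomorphism $\xi(h)=\val'(X^h)$.

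\begin{lemma}
\label{lem:monomial}
We have $\val'\big(\sum_hc_hX^h\big)=\min_h\big(\val(c_h)+\xi(h)\big)$.
\end{lemma}

\begin{proof}
Put $Y^h=\pi^{-\xi(h)}X^h$, and let $\overline\CT$ be the quantum torus over $\Frac(R/\pi)$ with the same relations as $\CT$. The residues of the $Y^h$ define a homomorphism
$$
\phi:\overline\CT\longrightarrow\overline F,
$$
where $\overline F$ is the residue skew field of $\val'$. We must show that $\phi$ is injective. If $v$ is not a root of unity modulo $\pi$, then $\overline\CT$ is simple and we are done.

Otherwise $\pi$ is, up to a unit, a cyclotomic polynomial in $v$, say of order $\ell$. In particular $R/\pi$ has characteristic zero. The ring $\overline\CT$ is an Azumaya algebra of some degree $N$. Its center is spanned by the monomials with exponents in
$$
M_0=\big\{h\in M\ \big|\ \{h,M\}\subset\ell\BZ\big\}.
$$
The automorphism $\theta$ identifies $\overline F$ with the residue skew field of $\val$, which is $\Frac\overline\CT$. So $\overline F$ is a division algebra of degree $N$. Its subring $\phi(\overline\CT)$ is also Azumaya of degree $N$. The algebra generated by this subring and the center of $\overline F$ has dimension $N^2$ over its own center. Since it lies in $\overline F$, the two centers coincide. Therefore the residue of $Y^h$ is central in $\overline F$ for every $h\in M_0$.

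For such $h$, the derivation $\pi^{-1}[Y^h,\cdot\,]$ preserves the valuation ring of $\val'$. It then also preserves the maximal ideal, which is generated by $\pi$. On $\overline\CT$ it induces the derivation
$$
Y^{h'}\longmapsto c\,\frac{\{h,h'\}}{\ell}\,Y^{h'}Y^h,\qquad c=\frac{v^\ell-1}{\pi}\bmod\pi,\qquad c\neq0 .
$$
Hence $\Ker\phi$ is stable under the operators $Y^{h'}\mapsto\{h,h'\}Y^{h'}$ for all $h\in M_0$. These operators separate the monomials, so $\Ker\phi$ is spanned by monomials. Monomials are invertible, so $\Ker\phi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:integral}]
The statement about the dimension was proved above. Suppose that $\theta$ sends all $e_{i,k}$ and $f_{i,k}$ into $\CB$. Then $\val'\geq0$ on these operators. By \eqref{eqn:saturated}, it suffices to show that $\val'\geq0$ on $\CB$.

We first show that $\val'\geq0$ on $\Gamma$. Fix $i$, put $d=d_i$, and write $e_{i,k}=\sum_a(w_{ia}/v)^ku_a$ as in \eqref{eqn:e}. For a Laurent polynomial $F(z_1,\dots,z_d)$ over $R$, let $e[F]$ be obtained from $F$ by replacing each monomial $z_1^{k_1}\cdots z_d^{k_d}$ with $e_{i,k_1}\cdots e_{i,k_d}$. Then $\val'(e[F])\geq0$, and
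$$
e[F]=\sum_{a_1,\dots,a_d}F(z_1,\dots,z_d)\,u_{a_1}\cdots u_{a_d},\qquad z_r=q^{-\#\{s<r\,:\,a_s=a_r\}}\,w_{ia_r}/v .
$$
Let $F$ be a monomial times $\prod_{s<r}(z_s-qz_r)$. Then only the terms with distinct $a_1,\dots,a_d$ survive. These terms are non-zero and are evaluated at distinct points, so we can choose the monomial so that $e[F]\neq0$. For every symmetric Laurent polynomial $g$ over $R$ and every $N\geq0$, we get
$$
e\big[g(vz)^NF\big]=g(w_{i1},\dots,w_{id})^N\,e[F].
$$
Hence $N\val'(g)+\val'(e[F])\geq0$ for all $N$, and so $\val'(g)\geq0$. Thus $\val'\geq0$ on $\Gamma$. Since $\sK_i^2$ is a unit of $\Gamma$, we also have $\val'(\sK_i)=0$. Therefore $\val'\geq0$ on $\Gamma\CE$.

Next, for integral $\mu$, the monomial $X^{0,\mu}$ occurs with coefficient $1$ in the orbit sum of $w^\mu$. By Lemma \ref{lem:monomial}, we get $\xi(0,\mu)\geq0$ for all such $\mu$, and hence $\xi(0,\mu)=0$. Applying Lemma \ref{lem:monomial} again gives $\val'(g)\leq\val(g)$ for all $g\in\Gamma$. So $\val(g)=0$ implies $\val'(g)=0$.

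Finally, $\CB$ is spanned by elements $b$ as in Lemma \ref{lem:generators}. For such a $b$, choose $g\in\Gamma$ with $\val(g)=0$ and $gb\in\Gamma\CE$. Then $\val'(b)=\val'(gb)\geq0$.
\end{proof}

\end{document}
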